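# Szegő entropy and Schrödinger maps below the scaling exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schrödinger map equation from the line to the hyperbolic plane is the gauge-invariant form of the defocusing cubic NLS. We prove that it generates a continuous global flow at the level of $L^2$, half a derivative below the scaling exponent, for large data that need not have limits at infinity. The phase space is a class of de Branges canonical systems defined by a weighted entropy. It contains the whole Szegő class and all Dirac operators with potentials in $(1+|x|)L^2(\mathbb R)$. The weight is sharp.

## 1. Introduction

### 1.1. Scattering and isospectral flows

The scattering data of the one-dimensional Dirac operator linearize the equation
$$iq_t+q_{xx}=2|q|^2q. \tag{1.1}$$
Bessonov and Denisov [4] found the exact range of direct scattering theory. Modified wave operators for a half-line Dirac operator exist if and only if its spectral measure has a finite logarithmic integral, and their construction extends to all canonical systems with this property. This Szegő class imposes no local smoothness. In terms of $q$, it is a nonlinear version of $H^{-1}$, see [3], [5].

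It is natural to ask whether the nonlinear evolution also exists on the whole class. There are two obstacles. Equation (1.1) is ill-posed in $H^s(\mathbb R)$ for $s\le-1/2$, see [10]. Also, scattering transforms fail to be injective already for square summable coefficients [17], [18], so one cannot define the flow by inverting them. We show that the answer is positive once the equation is written for the Hamiltonian of the canonical system. Moreover, no decay of the potential is needed.

### 1.2. Schrödinger maps

Equip $\mathbb C_+$ with the metric $|dw|/\operatorname{Im}w$. Let $d$ be the distance and $|v'|$ the hyperbolic speed of a path $v$. The Schrödinger map equation is
$$iu_t+u_{xx}=\frac{2u_x^2}{u-\bar u},\qquad u\colon\mathbb R^2\to\mathbb C_+. \tag{1.2}$$
If $2q$ is the velocity $u_x$ written in a suitable parallel frame, then $q$ solves (1.1). The scaling of (1.2) preserves $\dot H^{1/2}$. Let $\mathcal S$ be the set of smooth maps $\mathbb R\to\mathbb C_+$ with relatively compact range and Schwartz derivative. On $\mathcal S$, the equation has a classical global flow $U_t$.

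For $w\in\mathbb C_+$ and a real $2\times2$ matrix $H\ge0$, put
$$H_w=\frac1{\operatorname{Im}w}\begin{pmatrix}1&\operatorname{Re}w\\ \operatorname{Re}w&|w|^2\end{pmatrix},\qquad \langle H,w\rangle=\tfrac12\operatorname{tr}(H_w^{-1}H).$$
Then $\langle H_u,w\rangle=\cosh d(u,w)$ and $\inf_w\langle H,w\rangle=\sqrt{\det H}$.

**Definition.** A **system** is a pair $(H,T)$. Here $H(\tau)\ge0$, $\tau\in\mathbb R$, is a measurable real matrix function with $\operatorname{tr}H=1$, and $T$ is a primitive of $\sqrt{\det H}$ with $T(\mathbb R)=\mathbb R$. Pairs that differ by a shift of $\tau$ represent the same system, which we denote by $H$. Systems **converge locally** if, for some representatives, $H_n\to H$ weak-$*$ in $L^\infty$ and $T_n\to T$ pointwise.

A map $u$ with $H_u\in L^1_{\rm loc}$ defines a system by $d\tau=\operatorname{tr}H_u\,dx$, $H\,d\tau=H_u\,dx$, $T=x$. We thus identify such **maps** with the systems for which $\det H>0$ a.e.

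Let $\Lambda(a,b)=\min(b,b^2/a)$, with $\Lambda(0,b)=b$, and
$$\mathcal E_N(H)=\inf_v\int_{\mathbb R}\Big[\langle H,v\rangle-T'+\Lambda\Big(T',\frac{|v'|}{N+|T|}\Big)\Big]d\tau. \tag{1.3}$$
The infimum is over locally absolutely continuous paths in $\mathbb C_+$. We call the integral the cost of $v$.

**Definition.** $\mathfrak X$ is the set of systems with $\mathcal E_1(H)<\infty$. We write $H_n\to H$ in $\mathfrak X$ if $H_n$ converges locally to $H$ and $\lim_{N\to\infty}\limsup_n\mathcal E_N(H_n)=0$.

A map $u$ lies in $\mathfrak X$ exactly when there is a path $v$ with
$$\int_{\mathbb R}\big(\cosh d(u,v)-1\big)dx<\infty,\qquad \frac{|v'|}{1+|x|}\in L^2+L^1 .$$
Here are three examples.

- Every measurable $u$ with relatively compact range and $d(u,i)\in L^2$ belongs to $\mathfrak X$. For such maps with values in a fixed hyperbolic disk, $L^2$ convergence implies convergence in $\mathfrak X$ (project $v$ to the disk).
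- Every potential with $q/(1+|x|)\in L^2+L^1$ gives a map in $\mathfrak X$ (take $v=u$). This includes all bounded $q$.
- Every uniformly Hölder map with exponent greater than $1/2$ belongs to $\mathfrak X$ (interpolate $u$ at the points $\pm\sqrt k$).

**Theorem 1.1.** *Every element of $\mathfrak X$ is a limit of maps from $\mathcal S$. The flow $U_t$ extends to a one-parameter group on $\mathfrak X$ such that $U_{t_n}H_n\to U_tH$ in $\mathfrak X$ whenever $t_n\to t$ and $H_n\to H$ in $\mathfrak X$.*

**Theorem 1.2.** *Let $H\in\mathfrak X$. For almost every $t$, the system $U_tH$ is a map $u(t,\cdot)$, and $H_u\in L^2_{\rm loc}(\mathbb R^2)$. If $u_n(t,x)$ are classical solutions whose data in $\mathcal S$ converge to $H$ in $\mathfrak X$, then $H_{u_n}\to H_u$ in $L^p_{\rm loc}(\mathbb R^2)$ for $1\le p<2$.*

Degenerate Hamiltonians cannot be left out of the phase space. Let $H=\operatorname{diag}(1,0)$ on $[0,1]$ and $H=\operatorname{diag}(\frac12,\frac12)$ elsewhere. This is a homogeneous string with one bead. For almost every $t$, the system $U_{-t}H$ is a map, and that map develops the bead at time $t$.

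The linear weight in (1.3) cannot be improved.

**Theorem 1.3.** *Let $u\in\mathcal S$ be nonconstant with compactly supported derivative. There are $u_n\in\mathcal S$ such that $u_n=u$ on $(-\infty,n]$ and $\sup_n\int_n^\infty|u_n'|^2x^{-2}dx<\infty$, but $U_2u_n$ does not converge locally to $U_2u$.*

If $|T|$ in (1.3) were replaced by any superlinear function of $|T|$, these $u_n$ would converge to $u$, and Theorem 1.1 would fail.

We now compare with earlier work. Harrop-Griffiths, Killip and Vişan [10] proved global well-posedness of (1.1) in $H^s(\mathbb R)$ for $s>-1/2$, which corresponds to maps smoother than $H^{1/2}$. Bessonov and Denisov [5] used the entropy to bound negative Sobolev norms of $L^2$ solutions. For the sphere as target, Banica and Vega [2] and Banica, Lucà, Tzvetkov and Vega [1] treated classes of data at the critical regularity. Jerrard and Smets [11] proved $L^2$ stability of smooth periodic solutions modulo translations, and found a drift like the one behind Theorem 1.3.

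Without decay, Kotani, Wang, Xu and Zhang [13] solved (1.1) for data in $W^{5,\infty}$ using Weyl functions, and Klaus [12] treated $M^{\infty,1}$. A preprint of Deya [7] treats white noise on the circle and also uses de Branges' inverse theorem. We know of no earlier deterministic flow for (1.2) below the scaling exponent.

Our statements concern $u$. We do not claim convergence of the potentials, and we do not cover white noise. As in [10], rough solutions are defined as limits of smooth ones. Theorem 1.5 below characterizes them intrinsically.

### 1.3. Toda maps and the Szegő class

Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and let $M(\tau,z)$ solve $JM'=zHM$, $M(0,z)=\mathbf 1$. For $z\in\mathbb C_+$, the solutions that are square integrable with weight $H$ at $\pm\infty$ are proportional, at the point $\tau$, to
$$\psi_\pm=(\mp m_\pm(\tau,z),\,1)^t.$$
The Weyl functions $m_\pm(\tau,\cdot)$ map $\mathbb C_+$ into itself.

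Following Remling [16], a **Toda map** from a pair $m_\pm$ to a pair $\tilde m_\pm$ is an entire matrix function $A$, real on $\mathbb R$, with $\det A=1$ and
$$A\psi_\pm=c_\pm\tilde\psi_\pm\quad\text{in }\mathbb C_+$$
for some scalar functions $c_\pm$. A Toda map from $H$ to $\tilde H$ refers to the Weyl functions at $\tau=0$. Remling proved that polynomial Toda maps are essentially transfer matrices, and raised the question of constructing integrable flows on canonical systems. The next theorem takes the place of uniqueness in inverse scattering.

**Theorem 1.4.** *Let $A$ be a Toda map between two systems $H,\tilde H$, with $A(0)=\mathbf 1$. If $c_+$ is of bounded type in $\mathbb C_+$, then $A=M(s,\cdot)$ and $\tilde H=H(\cdot+s)$ for some $s\in\mathbb R$.*

The **Szegő class** consists of the systems with $\log\operatorname{Im}m_\pm(0,\lambda)\in L^1(d\lambda/(1+\lambda^2))$. For any trace-normed Hamiltonian, this condition implies $T(\mathbb R)=\mathbb R$ [3]. Take a representative with $T(0)=0$ and an outer function $D$ with $|D|^2=\operatorname{Im}m_+$ on $\mathbb R$. The reflection coefficient is
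$$r=\frac{D}{\overline D}\cdot\frac{\overline{m_+}+m_-}{m_++m_-}.$$

**Theorem 1.5.** (a) *For $H\in\mathfrak X$, the system $\tilde H=U_tH$ is the only one for which there is a Toda map $A$ from $H$ to $\tilde H$ such that*
$$A(0)=\mathbf 1\quad\text{and}\quad c_+(z)\,e^{-2itz^2-i(\tilde T(0)-T(0))z}\ \text{ is outer.} \tag{1.4}$$
(b) *The Szegő class is an invariant subset of $\mathfrak X$. On it, $U_t$ multiplies $r$ by $e^{4it\lambda^2}$, up to a unimodular constant.*

Section 2 deals with general canonical systems. Its main tool is a maximum principle for Toda maps, Lemma 2.1. In Section 3 we use it to compare evolution in time at frequency $R$ with propagation in space over a distance of order $R$. The Appendix contains three technical proofs.

### 1.4. Notation

- $y=\operatorname{Im}z$, $\lambda$ is real, and $f^\pm=\max(\pm f,0)$.
- Unless stated otherwise, $N$ and $R$ belong to $\{2,4,8,\dots\}$.
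- $P[f]$ is the Poisson integral of $f\in L^1(d\lambda/(1+\lambda^2))$. An analytic function $f$ is outer if $\log|f|=P[\log|f|]$.
- $\rho(z)=|z+i|^2/y$. Note that $\rho\ge4$ and $d(z,i)\le\log\rho(z)$.
- $\mathcal O$ denotes any function on $\mathbb C_+$ with $|\mathcal O|\le P[e]\le C\log\rho$ for some $e\ge0$ and an absolute constant $C$. On $\mathbb R$, it denotes a function bounded by such an $e$.

## 2. Canonical Hamiltonian systems

### 2.1. Preliminaries

We use three classical facts, see [6], [15, Chapters 4 and 5] and [14, Lecture 16].

**(F1)** The map $H|_{\mathbb R_+}\mapsto m_+(0,\cdot)$ is injective on trace-normed Hamiltonians. It is continuous from the weak-$*$ topology to locally uniform convergence. The same holds for $m_-$ and $\mathbb R_-$.

**(F2)** Let $B$ be a real entire matrix function with $\det B=1$, $B(0)=\mathbf 1$ and $(B^*JB-J)/i\ge0$ in $\mathbb C_+$. Then $B$ is the transfer matrix of a trace-normed Hamiltonian on a finite interval.

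**(F3)** An entire function of bounded type in both half-planes has finite exponential type, equal to its exponential growth rate along the imaginary axis. The entries of $M(\tau,\cdot)$ are such functions, of type at most $|T(\tau)-T(0)|$.

If $m$ is analytic, $\operatorname{Im}m\ge0$ and $|m(i)|\le C$, then $m+i$ is outer, and the Schwarz lemma gives $\log|m+i|=\mathcal O$. Evaluating a majorant at $iR$, we get
$$\int_{\mathbb R}\frac{|\mathcal O|\,d\lambda}{\lambda^2+R^2}\le\frac{C\log R}{R}\le CR^{-1/2}. \tag{2.1}$$

Let $Y=Y_2\psi_+$ be a Weyl solution and $\mathcal F=-\operatorname{Im}(Y_1\overline{Y_2})=|Y_2|^2\operatorname{Im}m_+$. The equation $JY'=zHY$ gives
$$\mathcal F'=-y\,Y^*HY=-2y\langle H,m_+\rangle\mathcal F. \tag{2.2}$$

### 2.2. A maximum principle for Toda maps

We normalize pairs as in [4, Section 2.4]. If $m_+(i)=a+ib$, the constant matrix $G=b^{-1/2}\left(\begin{smallmatrix}1&a\\0&b\end{smallmatrix}\right)$ is a Toda map to a pair with $m_+(i)=i$. For a Toda map $A$, put
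$$\hat A=\tilde GAG^{-1},\qquad h_A=-\log|c_+|+\frac12\log\frac{\operatorname{Im}m_+(i)}{\operatorname{Im}\tilde m_+(i)}.$$
The function $h_A=h_{\hat A}$ is harmonic and is additive under composition. It has boundary values a.e., since $c_+=A_{22}-A_{21}m_+$.

In the next proof we subtract a Cauchy integral to obtain an entire function. This device comes from the proof of de Branges' ordering theorem [6].

**Lemma 2.1.** *For every Toda map $A$, there are real entire matrix functions $E_\pm$ such that*
$$\log\|\hat A\|=|h_A|+\mathcal O,\qquad \log^+\|E_\pm\|=(\mp h_A)^++\mathcal O. \tag{2.3}$$
*Moreover, with $\mathbb D_R=\{z\in\mathbb C_+:|z|<R\}$ and integration over area,*
$$h_A\le CR^{-2}\iint_{\mathbb D_{2R}}h_A^++C\log R+\mathcal O\quad\text{in }\mathbb D_R. \tag{2.4}$$

**Proof.** We may assume that $m_+(i)=\tilde m_+(i)=i$. Put $W=m_++m_-=\det(\psi_-,\psi_+)$ and
$$Q=-\frac{\psi_+\psi_-^t+\psi_-\psi_+^t}{2W}.$$
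This is the Weyl matrix. It is symmetric, $\operatorname{Im}Q\ge0$, and $\|Q(i)\|\le C$ because $|W(i)|\ge\max(1,|m_-(i)|)$. Hence
$$Q(z)=Q_0+Q_1z+\int_{\mathbb R}\Big(\frac1{\lambda-z}-\frac\lambda{1+\lambda^2}\Big)d\nu(\lambda),\qquad \int_{\mathbb R}\frac{\operatorname{tr}d\nu}{1+\lambda^2}\le C,$$
where $Q_0$, $Q_1\ge0$ and $\nu\ge0$ are real and symmetric. This formula also defines $Q$ in $\mathbb C_-$. From $\det A=1$ we get $c_+c_-\tilde W=W$, so $\tilde Q=AQA^t$.

Since $\psi_+\psi_-^t-\psi_-\psi_+^t=WJ$, the functions $g_\pm=A(Q\mp J/2)$ satisfy
$$g_+=-c_+\frac{\tilde\psi_+\psi_-^t}{W},\qquad g_-=-\frac1{c_+}\frac{\tilde\psi_-\psi_+^t}{\tilde W}.$$
We have $\log|\psi_+|=\mathcal O$ and $\log^+|1/W|=\mathcal O$. Also,
$$|\psi_+|^{-1}\le|\psi_-|/|W|\le1+(1+|m_+|)/|W|.$$
The same holds for the second pair. Therefore
$$\log\|g_\pm\|=\mp h_A+\mathcal O. \tag{2.5}$$
As $AJ=g_--g_+$, this gives the upper bound for $\log\|A\|$ in (2.3). The lower bound follows from $|c_+|\le\|A\||\psi_+|$, $|c_+|^{-1}\le\|A^{-1}\||\tilde\psi_+|$ and $\|A^{-1}\|=\|A\|$.

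If $B$ is a real entire matrix function and $L>0$, then
$$A(z)Q(z)B^t(z)-\int_{[-L,L]}\frac{A(\lambda)\,d\nu(\lambda)\,B^t(\lambda)}{\lambda-z}$$
extends analytically across $(-L,L)$, because difference quotients of entire functions are entire. For $B=A$, Stieltjes inversion gives $d\tilde\nu=A\,d\nu\,A^t$. Thus
$$\begin{pmatrix}d\nu&d\nu\,A^t\\A\,d\nu&d\tilde\nu\end{pmatrix}\ge0, \tag{2.6}$$
and the variation of $A\,d\nu$ is at most $C(\operatorname{tr}d\nu+\operatorname{tr}d\tilde\nu)$. So the integral
$$\mathcal C(z)=\int_{\mathbb R}\Big(\frac1{\lambda-z}-\frac\lambda{1+\lambda^2}\Big)A\,d\nu$$
converges. Its entries are differences of Herglotz functions bounded by $C$ at $i$, whence $\log^+\|\mathcal C\|=\mathcal O$. Taking $B=\mathbf 1$, we see that $E_\pm=g_\pm-\mathcal C$ are entire. Now (2.5) completes the proof of (2.3).

Finally, $\log^+\|E_-\|$ is subharmonic in $\mathbb C$ and symmetric about $\mathbb R$. The mean value inequality on disks of radius $R$, together with $\iint_{\mathbb D_{2R}}\log\rho\le CR^2\log R$, gives (2.4). ∎

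### 2.3. Transfer matrices and entropy

For $I=[\tau_1,\tau_2]$, the transfer matrix $M_I=M(\tau_2,\cdot)M(\tau_1,\cdot)^{-1}$ is a Toda map between the Weyl functions at the endpoints. Write $h_I=h_{M_I}$ and $\ell_I=T(\tau_2)-T(\tau_1)$, and define
$$\mathcal K(I,R)=\int_I\big(\langle H,m_+(\tau,iR)\rangle-T'\big)d\tau .$$
The integrand is nonnegative. For $R=1$ it is one half of the entropy density of [4, Section 2.4].

**Lemma 2.2.** *We have $h_I\ge\ell_Iy-\log\rho$, $\;h_I^-=\mathcal O$, and $h_I=\ell_Iy+P[h_I]$. If $I\subset I'$, then $|h_I|\le|h_{I'}|+\mathcal O$. Moreover,*
$$\mathcal K(I,R)=\frac1\pi\int_{\mathbb R}\frac{|h_I|\,d\lambda}{\lambda^2+R^2}+O(R^{-1/2}), \tag{2.7}$$
*and the same holds with $h_I$ in place of $|h_I|$.*

**Proof.** Integrate (2.2) and apply Harnack's inequality to $\operatorname{Im}m_+$ at both endpoints. This gives
$$\Big|h_I(z)-y\int_I\langle H,m_+(\tau,z)\rangle\,d\tau\Big|\le\log\rho(z), \tag{2.8}$$
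and the first claim follows. By (2.3), $\log^+\|E_+\|\le C\log\rho$. Averaging over unit disks improves this to $\log^+\|E_+(z)\|\le C\log|z+2i|$ in $\mathbb C_+$. Hence $h_I^-=\mathcal O$, and additivity gives the comparison with $h_{I'}$.

By (F3) and (2.3), $|h_I|$ is bounded by $\ell_Iy$ plus a Poisson integral. So $h_I=cy+P[h_I]$ with $c\le\ell_I$, and the first claim forces $c=\ell_I$. Now (2.8) at $z=iR$ and (2.1) give (2.7). ∎

The next lemma is proved in the Appendix.

**Lemma 2.3.** (a) *For any $R>0$, the path $m=m_+(\cdot,iR)$ satisfies $\Lambda(T',|m'|/R)\le12(\langle H,m\rangle-T')$.*

(b) *Let $I=\{a\le T\le b\}$ and $I'=\{a-R/4\le T\le b+R/4\}$. For every path $v$,*
$$\mathcal K(I,R)\le C\int_{I'}\big[\langle H,v\rangle-T'+\Lambda(T',|v'|/R)\big]d\tau+CR^{-3}.$$

Let $I_R=\{|T|\le R\}$. Given $N$, put $\Delta_N=I_N$ and $\Delta_R=I_R\setminus I_{R/2}$ for $R>N$. Define
$$\mathcal K_N=\sum_{R\ge N}\mathcal K(\Delta_R,R),\qquad \varepsilon(R)=R^{-2}\int_{-R}^R|h_{I_R}|\,d\lambda,\qquad \mathcal L_N=\sum_{R\ge N}\varepsilon(R).$$
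We will often use the relations
$$\sum_{R\ge N}R^{-2}\chi_{[-R,R]}(\lambda)\asymp\frac1{\lambda^2+N^2},\qquad \Lambda(a,cb)\le c^2\Lambda(a,b)\quad(c\ge1). \tag{2.9}$$

**Proposition 2.4.** *For every system, the quantities $\mathcal E_N+N^{-1/2}$, $\mathcal K_N+N^{-1/2}$ and $\mathcal L_N+N^{-1/2}$ are comparable, with absolute constants. In particular, $\mathcal E_N(H)\to0$ for $H\in\mathfrak X$.*

**Proof.** Apply Lemma 2.3(b) to the components of each $\Delta_R$. The enlarged intervals have bounded overlap, and $N+|T|\le3R$ on them. Hence $\mathcal K_N\le C\mathcal E_N+CN^{-3}$.

Conversely, take $v=m_+(\cdot,iR)$ on $\Delta_R$. By the Schwarz lemma, its jumps have length at most $\log2$. A jump of length $\delta$ at $\tau$ can be replaced by a geodesic on a short interval. Since $\Lambda(a,b)\le b$, this costs at most $\delta/(N+|T(\tau)|)$ plus an arbitrarily small amount. By Lemma 2.3(a), the resulting path has cost at most $C\mathcal K_N+C/N$.

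Let $h_R$ be the sum of $h_I$ over the components $I$ of $\Delta_R$. Then
$$\sum_{N\le R'\le R}\big(|h_{R'}|-2h_{R'}^-\big)\le|h_{I_R}|\le\sum_{N\le R'\le R}|h_{R'}|.$$
Multiply by $R^{-2}\chi_{[-R,R]}$, integrate, and sum over $R$. By (2.9), (2.1) and Lemma 2.2, this compares $\mathcal L_N$ with $\mathcal K_N$. For the last claim, note that $\mathcal L_N$ is the tail of a convergent series. ∎

Local convergence is metrizable. Indeed, each system has a unique representative with $\int e^{-|\tau|}T\,d\tau=0$, and these representatives converge whenever some do. Two further facts are proved in the Appendix.

**Lemma 2.5.** *For $H\in\mathfrak X$, there are $u_n\in\mathcal S$ converging locally to $H$ with $\mathcal E_N(u_n)\le C(\mathcal E_N(H)+N^{-1/2})$ for all $N\le n$. In particular, $u_n\to H$ in $\mathfrak X$.*

**Lemma 2.6.** *If maps $u_n$ converge locally to a map $u\in\mathfrak X$, then $H_{u_n}\to H_u$ in $L^1_{\rm loc}(\mathbb R)$.*

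### 2.4. Toda maps of bounded type

**Proof of Theorem 1.4.** The function $|h_A|$ has a harmonic majorant, so $h_A(iy)=O(y)$ as $y\to\infty$. Put $B=\tilde M(\tau,\cdot)A$. Since $\tilde T$ is unbounded, Lemma 2.2 lets us choose $\tau>0$ with $h_B(iy)\ge y$ for large $y$. We claim that
$$(B^*JB-J)/i\ge0\quad\text{in }\mathbb C_+. \tag{2.10}$$
This inequality is unchanged if $B$ is replaced by $\hat B$. While proving it, we may therefore use the notation of the proof of Lemma 2.1, applied to $B$.

By (2.5), $g_+(iy)\to0$. Dominated convergence gives $\mathcal C(iy)=o(y)$. Hence $E_+(iy)=o(|y|)$ as $y\to\pm\infty$. By (2.3), the entries of $E_+$ are of bounded type in both half-planes, so they have exponential type zero by (F3). The Phragmén–Lindelöf theorem, applied to $(E_+(z)-E_+(0))/z$, shows that $E_+$ is a real constant.

Thus $g_+=E_++\mathcal C$, and the block function
$$\mathbf Q=\begin{pmatrix}Q&g_+^t\\g_+&\tilde Q\end{pmatrix}=\begin{pmatrix}Q&(Q+J/2)B^t\\B(Q-J/2)&BQB^t\end{pmatrix}$$
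has a Herglotz representation with the nonnegative measure (2.6) and a nonnegative linear term. So $\operatorname{Im}\mathbf Q\ge0$. For $X=\binom{-J}{JB}$, the identity $B^tJB=J$ gives
$$\mathbf QX=-\frac12\binom{\mathbf 1}{B},\qquad X^*\mathbf QX=\frac12(B^*JB-J).$$
This proves (2.10).

By (F2), $B$ is the transfer matrix of a Hamiltonian on some interval $[0,L]$. Follow this Hamiltonian by $\tilde H|_{[\tau,\infty)}$. The result has Weyl function $m_+(0,\cdot)$, so it equals $H|_{\mathbb R_+}$ by (F1). Hence $B=M(L,\cdot)$, and therefore $m_\pm(L,\cdot)=\tilde m_\pm(\tau,\cdot)$. Applying (F1) on both half-lines, we obtain the theorem with $s=L-\tau$. ∎

## 3. Schrödinger maps

### 3.1. Smooth solutions

We recall the classical theory. It follows from the gauge equivalence of (1.1) and (1.2) [8], [19] and from the theory of (1.1) in the Schwartz class [9].

Every datum in $\mathcal S$ gives a unique global solution with $u_x$ smooth in $t$ with values in the Schwartz space. The limits $u(\pm\infty)$ do not depend on $t$. With $S=-JH_u$, equation (1.2) is the compatibility condition of the Lax pair
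$$F_x=zSF,\qquad F_t=(2z^2S-zSS_x)F,\qquad F(0,0,z)=\mathbf 1. \tag{3.1}$$
The matrix $F$ is real and entire in $z$, with $\det F=1$ and $F(t,x,0)=\mathbf 1$.

The first equation has a Jost solution $Y$ with $e^{-izx}Y\to(-u(+\infty),1)^t$ as $x\to+\infty$. The function $e^{-izx}Y$ is continuous on $\mathbb R^2\times\overline{\mathbb C_+}$ and bounded for bounded $t$, and $e^{2itz^2}Y$ solves both equations. There is a similar solution at $-\infty$.

It follows that $F(t,x,\cdot)$ is a Toda map from the Weyl functions at $(0,0)$ to those at $(t,x)$, with $c_+=e^{2itz^2}Y_2(t,x)/Y_2(0,0)$. By (2.2), $e^{2yx}\mathcal F$ is nonincreasing in $x$. So $e^{2yx}|Y_1Y_2|\ge\operatorname{Im}u(+\infty)$, and $e^{-izx}Y_2$ is bounded away from zero. Therefore
$$h_{F(t,x,\cdot)}=2t\operatorname{Im}z^2+xy+\beta_{t,x}(z), \tag{3.2}$$
where $\beta_{t,x}$ is harmonic in $z$, jointly continuous up to the real line, and bounded for bounded $t$. In particular, $\beta_{t,x}=P[\beta_{t,x}]$.

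### 3.2. The main estimate

**Proposition 3.1.** *For every $t_0>0$ there are $\eta,N_0,\kappa,C>0$ with the following property. If $u\in\mathcal S$, $N\ge N_0$, $\mathcal E_N(u)\le\eta$, $|t|\le t_0$ and $|x|\le N$, then*
$$N^{-2}\int_{-N}^N|\beta_{t,x}|\,d\lambda\le C\big(\varepsilon(\kappa N)+N^{-1/2}\big), \tag{3.3}$$
$$\int_{\mathbb R}\frac{|\beta_{t,x}|\,d\lambda}{\lambda^2+N^2}+\mathcal E_N(U_tu)\le C\big(\mathcal E_N(u)+N^{-1/2}\big). \tag{3.4}$$
*Here $\varepsilon$ refers to the initial datum $u$.*

**Proof.** Fix a dyadic $\kappa\ge8t_0+2$. Let $R\ge N$, $\beta=\beta_{t,x}$ and
$$\mathcal B_R=\int_{\mathbb R}\frac{|\beta|\,d\lambda}{\lambda^2+R^2}.$$
Let $I^+$ and $I^-$ be the intervals $0\le T\le\kappa R$ and $-\kappa R\le T\le0$ for the initial datum. Consider the Toda maps $A_+=FM_{I^+}^{-1}$ and $A_-=(FM_{I^-})^{-1}$. They satisfy $h_{A_\pm}=\pm h_F-h_{I^\pm}$.

In $\mathbb D_{2R}$ we have $|2t\operatorname{Im}z^2+xy|\le(\kappa-1)Ry$. By (3.2) and Lemma 2.2,
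$$h_{A_\pm}\le|\beta|-Ry+\log\rho\quad\text{in }\mathbb D_{2R}.$$
Elementary bounds for the Poisson kernel give, for $z\in\mathbb D_{2R}$,
$$|\beta(z)|\le CR^2\mathcal B_R/y,\qquad \int_{-2R}^{2R}|\beta(\lambda+iy)|\,d\lambda\le CR^2\mathcal B_R.$$
By the first bound, $|\beta|-Ry$ can be positive only for $y\le C\sqrt{R\mathcal B_R}$. By the second,
$$R^{-2}\iint_{\mathbb D_{2R}}h_{A_\pm}^+\le C\sqrt R\,\mathcal B_R^{3/2}+C\log R.$$
Apply (2.4) and pass to boundary values. Almost everywhere on $[-R,R]$, we obtain
$$\pm\beta\le h_{I^\pm}+C\sqrt R\,(1+\mathcal B_R^{3/2})+\mathcal O.$$
Since $I^\pm\subset I_{\kappa R}$, Lemma 2.2 and (2.1) give
$$R^{-2}\int_{-R}^R|\beta|\,d\lambda\le\kappa^2\varepsilon(\kappa R)+CR^{-1/2}(1+\mathcal B_R^{3/2}). \tag{3.5}$$

Sum over $R\ge N$, using (2.9), Proposition 2.4 and $\mathcal B_R\le\mathcal B_N$:
$$\mathcal B_N\le C_1\big(\mathcal E_N(u)+N^{-1/2}+N^{-1/2}\mathcal B_N^{3/2}\big).$$
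Choose $\eta$ and $N_0$ with $C_1(\eta+2N_0^{-1/2})<1$. Then $\mathcal B_N\ne1$ on the rectangle $|t|\le t_0$, $|x|\le N$. But $\mathcal B_N$ is continuous there and vanishes at the origin. Hence $\mathcal B_N<1$. This proves (3.3) and the bound for the integral in (3.4).

Since $\mathcal E_R\le\mathcal E_N$, estimate (3.3) holds with any $R\ge N$ in place of $N$. For $U_tu$, the boundary function $h_{I_R}$ equals $\beta_{t,R}-\beta_{t,-R}$. Summing over $R$ gives $\mathcal L_N(U_tu)\le C(\mathcal L_N(u)+N^{-1/2})$, and Proposition 2.4 finishes the proof. ∎

### 3.3. Construction of the flow

Write $H\Rightarrow_t\tilde H$ if there is a Toda map satisfying (1.4), that is,
$$A(0)=\mathbf 1,\qquad h_A=2t\operatorname{Im}z^2+(\tilde T(0)-T(0))y+P[h_A].$$
Composing with transfer matrices and using Lemma 2.2, we see that this relation does not depend on the representatives. Times add under composition.

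**Lemma 3.2.** *Given $H$ and $t$, at most one system satisfies $H\Rightarrow_t\tilde H$. For fixed representatives, $A$ is unique.*

**Proof.** Take two such systems $\tilde H_1,\tilde H_2$, with Toda maps $A_1,A_2$. By Theorem 1.4, $A_2A_1^{-1}=\tilde M_1(s,\cdot)$ and $\tilde H_2=\tilde H_1(\cdot+s)$. Comparing the coefficients of $y$ gives $\tilde T_2(0)=\tilde T_1(s)$, so the systems coincide. If the representatives coincide and $s\ne0$, then $\tilde T_1$ is periodic, which is impossible. ∎

**Proposition 3.3.** *Let $u_n\in\mathcal S$, $u_n\to H$ in $\mathfrak X$, and $t_n\to t$. Then $U_{t_n}u_n$ converges in $\mathfrak X$ to a system $\tilde H$ such that $H\Rightarrow_t\tilde H$ and*
$$\mathcal E_N(\tilde H)\le C\big(\limsup_n\mathcal E_N(U_{t_n}u_n)+N^{-1/2}\big). \tag{3.6}$$

**Proof.** Translations in $x$ commute with the flow, and bounded translations change $\mathcal E_N$ by a bounded factor. So we may assume that the convergent representatives have $T_n(0)=T(0)=0$. Represent $U_{t_n}u_n$ by $(\tilde H_n,\tilde T_n)$ with $\tilde T_n(0)=0$. By (3.4),
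$$\lim_N\limsup_n\mathcal E_N(\tilde H_n)=0. \tag{3.7}$$
By Lemma 3.2 and metrizability, it suffices to find, inside any subsequence, a further subsequence with the required properties.

*Step 1: compactness.* Fix $x$, and write $F_n=F_n(t_n,x,\cdot)$. Choose $N\ge\max(|x|,N_0)$ with $\mathcal E_N(u_n)\le\eta$ for large $n$. By (2.3), (3.2) and (3.4), the nonnegative subharmonic functions $\log\|\hat F_n\|$ have bounded integrals over each disk. Hence $\{\hat F_n\}$ is locally bounded. The normalizing matrices $G_n$ of the initial data converge by (F1), and
$$F_n(z)=G_n^{-1}\hat F_n(0)^{-1}\hat F_n(z)G_n.$$
So $\{F_n\}$ is locally bounded too.

The derivative of $F_n(t_n,x,z)F_n(t_n,0,z)^{-1}$ at $z=0$ is $-J\int_0^xH_{U_{t_n}u_n}$. Thus the sequence $\tilde T_n^{-1}(x)$ is bounded for each $x$. Pass to a subsequence along which $\tilde H_n\to\tilde H$ weak-$*$, while $\tilde T_n\to\tilde T$ and $F_n(t_n,0,\cdot)\to A$ locally uniformly. Then $\tilde T$ is Lipschitz and $\tilde T(\mathbb R)=\mathbb R$.

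*Step 2: the limit is a system.* The inequalities $\tilde T_n'\le\langle\tilde H_n,w\rangle$ pass to the limit, so $\tilde T'\le\sqrt{\det\tilde H}$. In particular, the Weyl functions of $\tilde H$ take values in $\mathbb C_+$. By (F1), those of $\tilde H_n$ converge to them, locally uniformly in $(\tau,z)$. For a bounded interval $I$ and large $R$,
$$\int_I\big(\sqrt{\det\tilde H}-\tilde T'\big)\le\int_I\big(\langle\tilde H,\tilde m_+(\tau,iR)\rangle-\tilde T'\big)\le\limsup_n\mathcal K_R(\tilde H_n).$$
The right side tends to zero as $R\to\infty$, by (3.7) and Proposition 2.4. Hence $\tilde T'=\sqrt{\det\tilde H}$.

*Step 3: entropy of the limit.* For large $n$, the interval $I=\{|\tilde T|\le R\}$ lies in $\{|\tilde T_n|\le2R\}$. The matrices $\hat M_I$ of $\tilde H_n$ converge locally uniformly to that of $\tilde H$. By (2.3), Lemma 2.2 and (2.1),
$$\varepsilon_{\tilde H}(R)\le4\liminf_n\varepsilon_{\tilde H_n}(2R)+CR^{-1/2}.$$
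Fatou's lemma and Proposition 2.4 give (3.6). Thus $\tilde H\in\mathfrak X$, and $\tilde H_n\to\tilde H$ in $\mathfrak X$.

*Step 4: identification.* The limit $A$ is a Toda map from $H$ to $\tilde H$ with $A(0)=\mathbf 1$. We have $h_A=2t\operatorname{Im}z^2+\beta$, where $\beta$ is the limit of the functions $\beta_n$ from (3.2). Along a subsequence, $P[|\beta_n|]$ converges to a harmonic majorant $p$ of $|\beta|$. By (3.4), $p(iN)/N\to0$. So $\beta$ is the Poisson integral of a signed measure, with no linear term.

On bounded sets, (2.3) gives $|\beta|\le\mathrm{const}+\mathcal O$. Therefore this measure is absolutely continuous, and $H\Rightarrow_t\tilde H$. ∎

**Remark 3.4.** In the normalization of this proof, the sequence $F_n(t_n,x,\cdot)$ is locally bounded for each $x$. Its limit points have the form $\tilde M(\tau,\cdot)A$ with $\tilde T(\tau)=x$. By Lemma 3.2, this set of matrices does not depend on the representative of $\tilde H$.

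**Proof of Theorems 1.1 and 1.5(a).** Density is Lemma 2.5. By Proposition 3.3 and Lemma 3.2, for each $H\in\mathfrak X$ there is exactly one system $U_tH$ with $H\Rightarrow_tU_tH$, and it lies in $\mathfrak X$. By (3.2), this extends the classical flow. Composition of Toda maps gives the group law.

Combining Lemma 2.5, (3.4) and (3.6), and adjusting $\eta$ and $N_0$, we obtain for all $H\in\mathfrak X$
$$\mathcal E_N(U_tH)\le C\big(\mathcal E_N(H)+N^{-1/2}\big)\quad\text{if }|t|\le t_0,\ N\ge N_0,\ \mathcal E_N(H)\le\eta. \tag{3.8}$$

Let $H_n\to H$ in $\mathfrak X$ and $t_n\to t$. Fix a metric for local convergence. By Lemma 2.5 and Proposition 3.3, we can choose $u_n\in\mathcal S$ within $1/n$ of $H_n$ such that $U_{t_n}u_n$ is within $1/n$ of $U_{t_n}H_n$, and $\mathcal E_N(u_n)\le C(\mathcal E_N(H_n)+N^{-1/2})$ for $N\le n$. Then $u_n\to H$ in $\mathfrak X$, so $U_{t_n}u_n\to U_tH$. Hence $U_{t_n}H_n\to U_tH$ locally. By (3.8), the convergence holds in $\mathfrak X$. ∎

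**Proof of Theorem 1.5(b).** In the Szegő class, the entropy formula of [4, Section 2.4] gives $\mathcal K(\mathbb R_+,1)<\infty$. By Lemma 2.3(a), the path $m_+(\cdot,i)$ has finite cost on $\mathbb R_+$. The left half-line is symmetric, and the two paths can be joined at finite cost. So the Szegő class lies in $\mathfrak X$.

Let $\tilde H=U_tH$ and $T(0)=\tilde T(0)=0$. Since $A(\lambda)\in SL_2(\mathbb R)$, on the real line we have
$$\operatorname{Im}\tilde m_\pm=\frac{\operatorname{Im}m_\pm}{|c_\pm|^2},\qquad \tilde W=\frac W{c_+c_-},\qquad \overline{\tilde m_+}+\tilde m_-=\frac{\overline{m_+}+m_-}{\overline{c_+}\,c_-}.$$
The functions $c_+$, $W$ and $\tilde W$ have finite logarithmic integrals, and hence so does $c_-$. Thus $\tilde H$ is in the Szegő class. By (1.4), $\tilde D=\zeta De^{2itz^2}/c_+$ with a unimodular constant $\zeta$. Substitution gives $\tilde r=\zeta^2e^{4it\lambda^2}r$. ∎

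### 3.4. Local smoothing

Identity (3.9) below is an analogue, for a null direction, of the identity that Jerrard and Smets [11] use for the binormal flow.

**Proof of Theorem 1.2.** For a smooth solution, expand $F=\mathbf 1+zF_1+z^2F_2+\dots$, and let $H_{jk}$ be the entries of $H_u$. By (3.1), $F_1$ is traceless, $\partial_xF_1=S$, and $dF_2=(dF_1)F_1+2S\,dt$. Put
$$\xi=-(F_1)_{21},\qquad \sigma=(F_1)_{11},\qquad w=\tfrac12\big((F_2)_{21}+\xi\sigma\big).$$
Then $\xi_x=H_{11}$, $\sigma_x=H_{12}$ and $dw=\xi\,d\sigma-H_{11}dt$. For a smooth function $\varphi$, the form $\alpha=(\varphi(\xi)-\xi\varphi'(\xi))\,d\sigma+\varphi'(\xi)\,dw$ satisfies
$$\alpha=\varphi(\xi)\,d\sigma-\varphi'(\xi)H_{11}\,dt,\qquad d\alpha=-\varphi''(\xi)H_{11}^2\,dx\wedge dt. \tag{3.9}$$

Now take solutions $u_n$ as in the theorem, normalized as in Proposition 3.3. Fix $t_*$ and $L>0$, and let $\tilde H=U_{t_*}H$. Let $\xi_*(\tau)$ be the coefficient $\xi$ of the matrix $\tilde M(\tau,\cdot)A$. Since $\xi_*'=\tilde H_{11}\ge(\tilde T')^2$, the compact sets $\xi_*(\{|\tilde T|\le L\})$ and $\xi_*(\{|\tilde T|=L+1\})$ are disjoint. Choose a convex $\varphi$ with $\varphi''=1$ near the first set, which is an interval, and $\varphi''=0$ near the second.

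By Remark 3.4 and the monotonicity of $\xi_n$ in $x$, there is $\delta>0$ such that the following holds for large $n$ and $|t-t_*|\le\delta$. We have $\varphi''(\xi_n)=1$ for $|x|\le L$. On the lines $|x|=L+1$, we have $\varphi''(\xi_n)=0$, and $\xi_n,\sigma_n,w_n$ are uniformly bounded. Also, $\int_{-L-1}^{L+1}\operatorname{tr}H_{u_n}dx$ is uniformly bounded.

Apply Stokes' theorem on $[t_*-\delta,t_*+\delta]\times[-L-1,L+1]$. On the sides where $x$ is fixed, $\alpha$ is a combination of $d\sigma_n$ and $dw_n$ with bounded constant coefficients. On the other two sides, $|\alpha|\le C\operatorname{tr}H_{u_n}dx$. So (3.9) bounds $\iint H_{11}^2$ over $|t-t_*|\le\delta$, $|x|\le L$, uniformly in $n$. The isometry $u\mapsto-1/u$ gives the same conclusion for $H_{22}$. By compactness in $t_*$, the sequence $H_{u_n}$ is bounded in $L^2_{\rm loc}(\mathbb R^2)$.

By Fatou's lemma, for almost every $t$ and all $L$,
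$$\liminf_n\int_{-L}^L(\operatorname{tr}H_{u_n(t,x)})^2dx<\infty.$$
Fix such a $t$. Along a subsequence, the functions $\tilde T_n^{-1}$ are bounded in $W^{1,2}(-L,L)$ and converge uniformly. Their limit is an absolutely continuous inverse of $\tilde T$. It maps null sets to null sets, so $\tilde T'>0$ a.e., and $U_tH$ is a map.

By Lemma 2.6, $H_{u_n}\to H_u$ locally in measure on $\mathbb R^2$. The $L^2$ bound gives the remaining claims. ∎

### 3.5. Sharpness of the weight

We send a fast wave packet through $u$ and show that it causes a shift that does not vanish in the limit.

**Proof of Theorem 1.3.** It suffices to consider large dyadic $n$. Fix $g\in C_c^\infty(-1,1)$ with $\|g\|_2=1$, put $l=n^{3/4}$, and set
$$g_n(x)=\theta\,n\,l^{-1/2}g\big((x-2n)/l\big)e^{-inx}.$$
Let $q_n$ be the potential of $u$ plus $g_n$, and let $u_n$ be the corresponding map that equals $u$ on $(-\infty,n]$. The required integral bound holds. Taking $v=u_n$ gives $\mathcal E_N(u_n)\le C(N^{-2}+\theta^2)$. Fix $\theta>0$ so small that Proposition 3.1, with $t_0=2$, applies for all large $N$.

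Let $\mathcal K^0$ and $\mathcal K^2$ denote $\mathcal K(\mathbb R_+,n)$ for $u_n$ and $U_2u_n$, respectively.

*At time $2$.* The function $p=e^{inx-in^2t}q_n(t,x+2n-2nt)$ solves (1.1). Its conserved energy $\int(|p_x|^2+|p|^4)$ is $O(n^{13/4})$, and $\|xp(0)\|_2=O(n^{7/4})$. Since $\frac d{dt}\|xp\|_2\le2\|p_x\|_2$, we get $\int_{-n}^\infty|q_n(2,x)|^2dx=O(n^{3/2})$. Lemma 2.3(b), with $v=U_2u_n$, gives $\mathcal K^2\to0$.

*At time $0$.* Let $f(x)$ be the position of $m_+(x,in)$ in the disk model centered at $u_n(x)$, using the parallel frame. Then $\mathcal K^0\ge2\|f\|_2^2$, with the norm taken over $\mathbb R_+$. Formula (4.1) and the motion of the frame give $f'=2nf-q_n+\overline{q_n}f^2$. Multiplying by $\overline{g_n}$ and integrating, we find
$$\theta^2n^2\le(\|g_n'\|_2+2n\|g_n\|_2)\|f\|_2+\|g_n\|_\infty^2\|f\|_2^2\le Cn^2(\|f\|_2+\|f\|_2^2).$$
Hence $\mathcal K^0\ge c>0$, with $c$ independent of $n$.

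*The shift.* Let $\beta_n$ be the function $\beta_{2,0}$ for $u_n$. Let $\gamma_0,\gamma_2$ be the limits on $\mathbb R$ of $h_{\{0\le T\le x\}}$ as $x\to+\infty$, at times $0$ and $2$. By Section 3.1, $\beta_{t,x}$ converges boundedly as $x\to+\infty$ to a limit independent of $t$. So $\beta_n=\gamma_0-\gamma_2$, and (2.7) gives $\beta_n(in)/n\ge c-o(1)$.

Lemma 2.3(b) and (2.7) give $\varepsilon(\kappa R)\le CR^{-1/2}$ for $R\le n/(2\kappa)$. On $|\lambda|\le n/(2\kappa)$ we estimate $\beta_n$ by (3.3). Elsewhere we use $\beta_n^-\le\gamma_0^-+|\gamma_2|$, together with (2.1) and (2.7). For each large fixed $N$, we obtain
$$\frac{\beta_n(iN)}N-\frac{\beta_n(in)}n\ge-\frac1\pi\int_{\mathbb R}\frac{\beta_n^-\,d\lambda}{\lambda^2+N^2}\ge-CN^{-1/2}-o(1).$$

Suppose that $U_2u_n\to U_2u$ locally. Step 1 of Proposition 3.3 needs only $\mathcal E_N(u_n)\le\eta$. So a subsequence of $F_n(2,0,\cdot)$ converges to a Toda map $A$ from $u$ to $U_2u$. It satisfies $h_A=4\operatorname{Im}z^2+\beta$, where $|\beta|$ has a harmonic majorant and $\lim_N\beta(iN)/N\ge c$.

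Let $F$ be the matrix (3.1) for $u$. By Theorem 1.4, $AF(2,0,\cdot)^{-1}$ is a transfer matrix of $U_2u$, and the corresponding shift preserves its Hamiltonian. This shift is nonzero because $c>0$. Thus $U_2u$ is periodic and belongs to $\mathcal S$, so it is constant. Then $u$ is constant, a contradiction. ∎

## 4. Appendix

### 4.1. Proof of Lemma 2.3

The path $m=m_+(\cdot,iR)$ solves $m'=-iR(H_{11}m^2-2H_{12}m+H_{22})$. Put
$$f=\frac{m-i}{m+i},\qquad s=\langle H,i\rangle,\qquad \mu=\tfrac12(H_{11}-H_{22})+iH_{12}.$$
Then $|\mu|^2=s^2-(T')^2$ and
$$f'=R(\mu+2sf+\bar\mu f^2),\qquad \langle H,m\rangle=\frac{s(1+|f|^2)+2\operatorname{Re}(\bar\mu f)}{1-|f|^2}. \tag{4.1}$$
These formulas do not use $\operatorname{tr}H=1$. Hence, at any given $\tau$, a constant $SL_2(\mathbb R)$ transformation lets us move a chosen point to $i$. Write $k=\langle H,m\rangle-T'$ and $k_v=\langle H,v\rangle-T'$, and note that
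$$\Lambda\big(a,\sqrt{b(b+2a)}\big)\le3b,\qquad a,b\ge0. \tag{4.2}$$
Moving $m(\tau)$ to $i$ gives $|m'|=2R\sqrt{k(k+2T')}$. This proves (a).

For (b), let $\delta=d(v,m)$ and $\phi=2\log\cosh(\delta/2)$. Then $0\le\phi\le\delta$. Where $T'>0$ we have $H=T'H_u$ for some $u$, and the triangle inequality gives
$$T'\delta^2\le4(k+k_v). \tag{4.3}$$
Move $v(\tau)$ to $i$, so that $|f|=\tanh(\delta/2)$ and $\phi=-\log(1-|f|^2)$. By (4.1), the motion of $m$ contributes $2R(k-k_v-\operatorname{Re}(\bar\mu f))$ to $\phi'$. The motion of $v$ contributes at most $|f||v'|$ in absolute value. Thus
$$k\le k_v+\frac{\phi'}{2R}+|f|\Big(|\mu|+\frac{|v'|}{2R}\Big).$$
For $b\ge0$, (4.3) gives
$$|f|b\le\tfrac14T'|f|^2+\Lambda(T',b)\le\tfrac14(k+k_v)+\Lambda(T',b).$$
Using this twice, together with (4.2), we get
$$k\le\phi'/R+9k_v+2\Lambda(T',|v'|/R).$$

Let $\chi$ be the piecewise linear function of $T$ that equals $1$ on $I$ and $0$ outside $I'$. Multiply the last inequality by $\chi^2$ and integrate. Integration by parts, the Cauchy–Schwarz inequality and (4.3) give
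$$\frac1R\int\chi^2\phi'\le\frac8{R^2}\int_{I'\setminus I}\chi\,\delta\,T'\le\frac12\int\chi^2(k+k_v)+CR^{-3}.$$
Absorbing the term with $k$ proves (b). ∎

### 4.2. Proof of Lemma 2.5

It suffices to consider large dyadic $n$. Let $w_\pm$ be the values of $m_+(\cdot,in)$ at the endpoints of $I_n$. Outside $I_n$, replace $H$ by the constants $H_{w_\pm}/\operatorname{tr}H_{w_\pm}$. For each $N\le n$, use on $I_n$ the path from the proof of Proposition 2.4, and continue it by $w_\pm$. Its cost is at most $C(\mathcal E_N(H)+N^{-1/2})$.

Now approximate $H$ in $L^1(I_n)$ by a smooth, positive definite, trace-normed function that equals the outer constants near the endpoints. Keep $T(0)$ fixed. By dominated convergence, the costs of our finitely many paths change by as little as we wish. The new system is a map $u_n\in\mathcal S$. If the $L^1$ errors tend to zero, then $u_n\to H$ locally. ∎

### 4.3. Proof of Lemma 2.6

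Since $T$ is strictly increasing, $T_n^{-1}\to T^{-1}$. Hence the integrals of $H_{u_n}$ over bounded intervals converge to those of $H_u$. It follows that, for every continuous $v$,
$$\int_{-L}^L(\cosh d(u_n,v)-1)\,dx\to\int_{-L}^L(\cosh d(u,v)-1)\,dx.$$
Since $\mathcal E_N(u)\to0$, we can choose $v$ to make the right side arbitrarily small. So $d(u_n,u)\to0$ in $L^2(-L,L)$, and $H_{u_n}\to H_u$ in measure. As $\|H_{u_n}\|\le\operatorname{tr}H_{u_n}$ and the integrals of the traces converge, the convergence holds in $L^1(-L,L)$. ∎
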